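\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\bF}{\mathbb{F}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\Narrow}{\mathsf{Narrow}}
\newcommand{\Store}{\mathsf{Store}}
\newcommand{\Agree}{\mathsf{Agree}}
\newcommand{\Select}{\mathsf{Select}}
\newcommand{\Draw}{\mathsf{Draw}}
\newcommand{\Send}{\mathsf{Send}}
\newcommand{\Count}{\mathsf{Count}}
\newcommand{\Unenc}{\mathsf{Unencode}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}

\title{Asynchronous Byzantine Agreement with\\ Quadratic Communication via Code Switching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give an asynchronous Byzantine agreement protocol for $n$ parties that sends $O(n^2)$ bits in expectation and tolerates an unbounded adversary who adaptively corrupts $(1/4-\epsilon)n$ parties. It uses private channels, but no trusted setup, cryptography, or erasures. It never errs, and it terminates with probability one. The communication is optimal up to a constant factor. The best previous bounds we know of against linearly many adaptive corruptions are $\tilde O(n^{5/2})$, or $\tilde O(n^{7/3})$ with cryptography. Our main step is a common coin built on the direction-by-direction code switching that Anshu, Breuckmann, Golowich, Nguyen, and Vazirani (FOCS'26) developed for fault-tolerant circuits.
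\end{abstract}

\tableofcontents

\section{Introduction}
Byzantine agreement \cite{PSL80} asks $n$ parties, some of which behave arbitrarily, to settle on one bit. No deterministic protocol can do so in an asynchronous network \cite{FLP85}. A supply of shared random bits removes this obstacle \cite{Rab83}, and given such a supply, $O(n^2)$ bits of communication suffice \cite{MMR15}. Parties with no trusted setup must produce the shared bits themselves, and this has been the dominant cost. Against an adversary who adaptively corrupts a constant fraction of the parties, known protocols sent $\Omega(n^3)$ bits until Mizrahi and Wattenhofer \cite{MW26} reached $\tilde O(n^{5/2})$. The known lower bound is $\Omega(n^2)$ \cite{BKLL20}. In this paper, we close the gap by showing that $O(n^2)$ bits suffice.

Our starting point is the work of Anshu, Breuckmann, Golowich, Nguyen, and Vazirani \cite{ABGNV26} on circuits with adversarial faults. They place data on a grid with many short axes, and they encode, unencode, and decode along one axis at a time. Every operation involves one short line, yet the data survives faults on an almost-linear number of positions. The reason is that the damage done by the faults stays inside a small \emph{closure} set. We use this mechanism to deposit a secret with the whole network, and later reveal it, at a cost close to $n$ rather than $n^2$. The closure takes on two further roles in our setting. It contains every position that can be made to wait forever, and every position whose data can leak.

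Section~\ref{sec:background} gives background, and Section~\ref{sec:result} states our result. We outline the construction in Section~\ref{sec:outline} and compare it to earlier work in Section~\ref{sec:prior}.

\subsection{Background on Agreement and Common Coins}
\label{sec:background}
Every pair of parties is joined by a private channel. The adversary decides when each message arrives. At any point it may corrupt a party, learn that party's entire history, and withdraw its undelivered messages. Each party holds an input bit. The honest parties must all output the same bit, which must be the input of one of them.

A \emph{common coin} is a protocol without inputs such that, for each $b\in\{0,1\}$, with constant probability all honest parties output $b$. Agreement reduces to an expected constant number of coins, plus $O(n^2)$ further bits.

\subsection{Main Result on Agreement}
\label{sec:result}
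\begin{theorem}[Informal statement of Theorems~\ref{thm:ba} and~\ref{thm:ae}]
\label{thm:inf}
For every constant $\epsilon>0$, the following protocols exist against $(1/4-\epsilon)n$ adaptive corruptions.
\begin{enumerate}
\item Asynchronous Byzantine agreement that never errs and terminates with probability $1$, using $O(n^2)$ bits and $O(\log n)$ time in expectation.
\item Asynchronous agreement among all but $o(n)$ honest parties, with error probability $1/n$, using $O(n^{2-\gamma})$ bits for an absolute constant $\gamma>0$.
\end{enumerate}
\end{theorem}

Every setup-free asynchronous agreement protocol tolerating $t$ corruptions sends $\Omega(t^2)$ messages in expectation \cite{BKLL20}. The first item therefore determines the communication complexity to be $\Theta(n^2)$ for every constant corruption rate below $1/4$. The second item shows that the quadratic cost is needed only to reach the last few parties.

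We do not reach corruption rates between $1/4$ and the optimal $1/3$, because we use errorless verifiable secret sharing. Our constants are also large, so the result is asymptotic.

\subsection{Coin via Code Switching}
\label{sec:outline}
Suppose that $M$ groups of parties each produce a random bit. A \emph{resilient function} \cite{AL93} combines these bits so that any $M/\log^3M$ of them are unlikely to affect the outcome, provided this set is chosen without seeing the other bits. An adaptive adversary does not respect that proviso. It first watches the bits being announced, and then corrupts or delays the groups that matter.

We therefore have each group deposit its secret with the whole network before anything is revealed. After that, corrupting the group can neither change the secret nor hold it back. Three issues arise.

First, revealing a secret that is Shamir-shared among all parties costs $n^2$ messages. We instead arrange about $n$ small committees, called \emph{cells}, in a grid $[\ell]^u$, where $u$ is a large constant. A secret is encoded along direction $1$, each resulting symbol is encoded along direction $2$, and so on, with fresh randomness every time. To reveal it, the cells unencode one direction at a time, and each cell talks only to the $u$ lines through it. This costs $\tilde O(n\ell)$ per secret.

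Second, the total cost $\tilde O(Mn\ell)$ must be below $n^2$, so there must be few groups, and they must be large. Our groups are the $M\approx n/\ell^2$ planes spanned by the first two directions. A plane cannot afford to compute all $n$ symbols jointly, so it switches codes in two stages. It first encodes along its own two directions. Each of its cells then encodes along the remaining directions independently. The total cost is $\tilde O(n^2/\ell)$, and taking $u$ large makes the work inside the planes negligible.

Third, the cells must decide which secrets to wait for. If they took the first ones to arrive, the adversary would again be choosing after seeing the values. So before revealing, the cells estimate how widely each secret has been deposited, by summing along one direction at a time. They then wait for every secret that is deposited almost everywhere. Such a secret always unencodes to some value, even if its plane was corrupt from the start.

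At this point almost all honest parties know the coin, and one all-to-all round of single bits informs the rest.

\subsection{Comparison to Prior Protocols}
\label{sec:prior}
The protocols of Ben-Or \cite{Ben83} and Bracha \cite{Bra87a} use local coins, and take exponential expected time against linearly many faults. Protocols based on verifiable secret sharing have polynomial cost \cite{CR93,ADH08}. They tolerate $t<n/3$, but every party deals secrets to everyone, and the cost is well above cubic. With a trusted setup and cryptography, quadratically many messages suffice \cite{CKS05}, and even fewer are possible \cite{BKLL20}.

The closest work is that of Mizrahi and Wattenhofer \cite{MW26}, who combine coins tossed by many committees. They obtain $\tilde O(n^{5/2})$ bits with perfect security for $t\le(1/4-\epsilon)n$. With cryptography they obtain $\tilde O(n^{7/3})$ times the security parameter for $t\le(1/3-\epsilon)n$. Both protocols take $O(\log n)$ time. Theorem~\ref{thm:inf} has the resilience and time of the first of these, with optimal communication.

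In synchronous networks, King and Saia \cite{KS11} obtained $\tilde O(n^{3/2})$ bits against an adaptive adversary, and asked about the asynchronous case. The idea of moving secrets to ever larger sets of parties by repeated Shamir sharing is theirs. Their protocol elects a few secrets in a tournament, and relies on earlier holders erasing them. Ours elects nothing and erases nothing.

From \cite[Sections~3.2 and~3.3]{ABGNV26} we take the grid, the switching of codes one direction at a time, and the analysis of decoding through closures. The closure bound is due to Kalachev and Panteleev \cite{KP25}. Replacing parties by committees goes back to Bracha \cite{Bra87b}. The gadgets in Section~\ref{sec:committee} are adapted from \cite{MMR15,ABY22,BCG93,FKT22,BKR94}. We include their proofs because we need guarantees that survive later corruptions.

\section{Preliminaries}
\subsection{Notation and Model}
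We write $[n]=\{1,\dots,n\}$, and $\mathbf 1[\cdot]$ for an indicator. Logarithms are base $2$, and $\tilde O$ hides powers of $\log n$. We fix $0<\epsilon<1/4$ and assume $n$ is sufficiently large. Hidden constants may depend on $\epsilon$. Let $\bF$ be the field of characteristic $2$ with $n^7\le|\bF|<2n^7$. We identify $[n]$ with a set of nonzero elements of $\bF$.

The parties share pairwise private authenticated channels. A computationally unbounded adversary chooses when each party starts and when each message is delivered. It sees the sender, recipient, length, and subprotocol label of every message. It may corrupt up to $(1/4-\epsilon)n$ parties at times of its choosing. It then learns their histories, controls them, and may withdraw their undelivered messages.

A party is \emph{intact} until it is corrupted, and \emph{honest} if it is never corrupted. Messages between honest parties are eventually delivered, and their longest delay is one unit of time. Communication counts the bits sent by intact parties. A party buffers the messages of a subprotocol until it starts that subprotocol, and keeps following it after producing an output.

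Any finite execution can be continued with no further corruptions. Hence a guarantee that does not assert eventual progress also holds for the execution up to a moment $\tau$, with ``honest'' read as ``intact at $\tau$.'' We call this \emph{applying the guarantee at $\tau$}.

\begin{definition}
A \emph{$p$-coin} is a protocol with the following properties whenever all honest parties start it. Every honest party outputs a bit. For every adversary and every $b\in\{0,1\}$, with probability at least $p$ all honest parties output $b$.
\end{definition}

\subsection{Closed Sets}
A \emph{flat} in $[\ell]^u$ is obtained by fixing some coordinates and leaving the others free. Its \emph{slices} in a free direction are obtained by fixing that coordinate too. A \emph{line} is a flat with one free direction.

\begin{definition}
For $0<\phi<1$, a set $W\subseteq[\ell]^u$ is \emph{$\phi$-closed} if every line either lies in $W$ or has fewer than $\phi\ell$ points in $W$. The \emph{$\phi$-closure} of $S$ is the intersection of all $\phi$-closed sets containing $S$.
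\end{definition}

The closure is itself $\phi$-closed, and it grows with $S$.

\begin{lemma}[\cite{KP25}]
\label{lem:closure}
The $\phi$-closure of $S$ has size at most $2^u(2^u/\phi)^u|S|$.
\end{lemma}
\begin{proof}
Call a flat with set of free directions $J$ \emph{dense} if it has at least $(\phi\ell/2^u)^{|J|}$ points of $S$. Let $W\supseteq S$ be the union of the dense flats. For each $J$ these flats are disjoint, so they cover at most $(2^u/\phi)^u|S|$ points. It remains to show that $W$ is closed. Suppose a direction-$i$ line has at least $\phi\ell$ points in $W$. If one of them is in a dense flat with $i\in J$, then the line lies in $W$. Otherwise at least $\phi\ell/2^u$ of them lie in disjoint dense flats with the same $J$. The flat through the line with free directions $J\cup\{i\}$ is then dense.
\end{proof}

\begin{fact}
\label{fact:slices}
Let $W$ be $\phi$-closed, and let $\Phi\not\subseteq W$ be a flat with $j$ free directions. In each free direction, fewer than $\phi\ell$ slices of $\Phi$ lie in $W$. Moreover $|W\cap\Phi|\le j\phi|\Phi|$.
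\end{fact}
\begin{proof}
If $\phi\ell$ slices lay in $W$, then so would every line of $\Phi$ crossing them, and hence all of $\Phi$. The size bound follows by induction on $j$.
\end{proof}

\subsection{Resilient Functions}
Ajtai and Linial constructed nearly balanced functions of $M$ bits on which any $q$ coordinates have influence $O(q\log^2M/M)$, and Meka made the construction explicit. We use the following consequence.

\begin{lemma}[\cite{AL93,Mek17}]
\label{lem:resilient}
For all large $M$ there is a polynomial-time computable $f:\{0,1\}^M\to\{0,1\}$ with the following property. Let $b\in\{0,1\}$, and let $G\subseteq[M]$ omit at most $M/\log^3M$ coordinates. With probability at least $0.3$, uniformly random bits on $G$ force $f=b$, whatever the other bits are.
\end{lemma}

\section{Gadgets for a Committee}
\label{sec:committee}
A \emph{committee} is a list of $m$ \emph{seats}, where $5\le m\le n$. Each seat is assigned to a party, and a party may hold many seats. Put $d=\lfloor(m-1)/4\rfloor$. The committee is \emph{sound} if at most $d$ of its seats are ever corrupted.

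All guarantees in this section assume soundness, and guarantees of progress also assume that all honest seats start. The exception is cost. In every committee, a call to $\Store$ or $\Agree$ costs $\poly(m,\log n)$ bits, since each seat has a fixed list of messages that it may send.

A \emph{sharing} of $s\in\bF$ is a polynomial $g$ of degree at most $d$ with $g(0)=s$, such that each honest seat $j$ holds $g(j)$. Seats can compute linear combinations of shared values locally. To \emph{open} a sharing to a recipient, they send it their shares. The recipient \emph{decodes}: it waits until $2d+1$ received values lie on one polynomial of degree at most $d$, and takes the constant term. At least $d+1$ of these values come from honest seats, so the result is correct. The Welch--Berlekamp algorithm performs this test in polynomial time.

We use Bracha's \emph{reliable broadcast} \cite{Bra87a}, which takes $O(1)$ time. If the sender is honest, all honest seats deliver its message and no other. For any sender, if one honest seat delivers a message, then all honest seats deliver that same message.

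\subsection{Approximate Agreement Gadget}
\begin{lemma}
\label{lem:narrow}
There is a gadget $\Narrow_k$ in which each seat inputs a bit and outputs a multiple of $2^{-k}$ within time $O(k)$. It uses $O(km^2)$ messages of $O(k)$ bits. Any two values output by intact seats differ by at most $2^{-k}$, even if these seats are corrupted later. Each such value lies between the least and greatest inputs given so far by honest seats.
\end{lemma}
\begin{proof}
We repeat the following step $k$ times, feeding each output into the next step. Suppose the honest inputs lie in $\{v,v'\}$. Each seat sends an echo of its input to everyone. It also echoes a second value if $d+1$ seats have echoed that value. It \emph{accepts} each value echoed by $m-d$ seats, and sends a vote for the first value it accepts. It outputs a value with $m-d$ votes, or the midpoint of two accepted values, whichever is available first.

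The first honest seat to echo a value has it as input, so only honest inputs are accepted or receive $m-d$ votes. Two values cannot both receive $m-d$ votes. The outputs therefore all lie in $\{v,(v+v')/2\}$ or all lie in $\{(v+v')/2,v'\}$.

Some value is the input of $d+1$ honest seats, so all honest seats accept it, and all vote. A value accepted by one honest seat has $d+1$ honest echoes, and so is accepted by all. Thus either the honest votes coincide or every honest seat accepts two values. In both cases all honest seats output.
\end{proof}

\subsection{Storage Gadget}
Below, a \emph{symmetric polynomial} is an $F(X,Y)=F(Y,X)$ of degree at most $d$ in each variable. Its \emph{$j$th row} is $F(j,Y)$. The next gadget is the verification phase of the secret sharing scheme of \cite{BCG93}.

\begin{lemma}
\label{lem:store}
There is a gadget $\Store$ in which each seat $j$ may be handed one polynomial $R_j$ of degree at most $d$, called its row, and may output a share. It has the following properties.
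\begin{enumerate}[label=(\alph*)]
\item Suppose that all honest seats are handed their rows of one symmetric polynomial, or that one honest seat outputs. Then all honest seats output within time $O(1)$.
\item When an intact seat first outputs, some intact seat holds a row, and a value $s$ is determined. Whatever happens later, the honest outputs form a sharing of $s$. If the rows held by intact seats at that moment are rows of a symmetric polynomial $F$, then $s=F(0,0)$.
\item Consider the execution up to some moment. Let $Z$ have degree at most $d$, satisfy $Z(0)=1$, and vanish at the seats corrupted by then. Let $\delta\in\bF$, and add $\delta Z(j)Z(Y)$ to each row $R_j$, keeping the adversary's actions fixed. Then the only messages that change are field elements sent between intact seats, and the output of each intact seat $j$ changes by $\delta Z(j)$.
\end{enumerate}
\end{lemma}
\begin{proof}
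A seat $j$ with a row sends $R_j(i)$ to each seat $i$. If it receives the value $R_j(i)$ from $i$, it reliably broadcasts $\mathrm{OK}(j,i)$. Each seat keeps a graph in which $i$ and $j$ are adjacent once it has delivered both $\mathrm{OK}(i,j)$ and $\mathrm{OK}(j,i)$.

A \emph{star} is a pair of sets $C\subseteq E$ with $|C|\ge m-2d$ and $|E|\ge m-d$, such that each seat of $C$ is adjacent to every other seat of $E$. A polynomial-time algorithm of \cite{BCG93} finds a star in any graph with a clique of size $m-d$. A seat adopts the first star that it finds, or that it receives and verifies in its own graph, and forwards this star to everyone. It then outputs the result of decoding the values sent to it by the seats of $E$.

In a star adopted by an honest seat, $C$ contains $d+1$ honest seats. Their rows are pairwise consistent, so they are rows of a unique symmetric polynomial $F$. The row of each honest $i\in E$ agrees with $F(i,Y)$ at these $d+1$ points, and so equals it. As $E$ has at least $2d+1$ honest seats, an adopting seat $j$ outputs $F(0,j)$. This gives (a): in the first case the honest seats form a clique, and in the second the forwarded star appears in every honest seat's graph.

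For (b), apply the previous paragraph at the moment of the first output. It gives a set $E$ whose intact seats hold rows of one $F$. Put $s=F(0,0)$. For any star $(C',E')$ adopted by an honest seat, $E\cap E'$ contains at least $m-3d\ge d+1$ honest seats. That star therefore defines the same $F$.

For (c), the value sent from $i$ to $j$ changes by $\delta Z(i)Z(j)$. This amount is symmetric in $i,j$, and is zero if either seat is corrupted. Hence every comparison has the same result. The values that $j$ decodes change by the evaluations of $\delta Z(X)Z(j)$, so decoding ends at the same point and its result changes by $\delta Z(j)$.
\end{proof}

\subsection{Agreement and Selection Gadgets}
An unsound committee must not be able to make its honest seats talk indefinitely. Our agreement gadget therefore makes a single attempt, in which a seat may explicitly \emph{fail}. We say that a committee \emph{stalls} if at least $d+1$ of its honest seats fail. The gadget uses the approximate coin of \cite{FKT22}.

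\begin{lemma}
\label{lem:agree}
There is a gadget $\Agree$ with bit inputs such that:
\begin{enumerate}[label=(\alph*)]
\item All bits output by intact seats are equal, even if these seats are corrupted later. Such a bit was earlier input by an honest seat.
\item Within time $O(\log n)$, all honest seats output or the committee stalls.
\item The probability that the committee is sound and an honest seat fails is at most $n^{-5}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $k=\lceil7\log n\rceil$ and $\eta=2^{-k}$. In Step 4 below, we read elements of $\bF$ as the multiples of $1/|\bF|$ in $[0,1)$. Seat $j$ does the following.
\begin{enumerate}
\item Run $\Narrow_k$ on the input, obtaining $v_j$.
\item Hand out the rows of a uniformly random symmetric polynomial. The committee runs $\Store$ once for each seat $i$; call the stored value $r_i$. \emph{Approve} $i$ upon obtaining a share of $r_i$. Reliably broadcast the set of the first $m-d$ approved seats. Wait for sets of size $m-d$ from $m-d$ senders, all of whose members $j$ has approved. Let $U_j$ be their union.
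\item For each $i$, run $\Narrow_k$ on $\mathbf 1[i\in U_j]$, obtaining $w_{ji}$.
\item From now on, send everyone each share of an $r_i$ once it is available. Decode every $r_i$ with $w_{ji}>0$, and let $T_j=\sum_iw_{ji}r_i\bmod 1$.
\item Run $\Narrow_1$ on $\mathbf 1[v_j>T_j]$. If the result is a bit, send it to everyone. Otherwise fail.
\end{enumerate}
A seat outputs a bit once $d+1$ seats have sent that bit in Step 5.

Item (a) follows from Lemma~\ref{lem:narrow}, since $0\le T_j<1$. If $w_{ji}>0$, then an honest seat approved $i$, so all honest seats obtain shares of $r_i$. Thus every step ends. At least $d+1$ honest seats then send a bit, or at least $d+1$ fail, which gives (b).

For (c), stop when an intact seat $j$ first finishes Step 3, and apply the earlier guarantees at that moment. Each of the $m-d$ sets that $j$ used omits $d$ seats. So at most $d(m-d)/(m-2d)\le2d$ seats belong to $d$ or fewer of these sets, and some intact seat $i$ belongs to more than $d$ of them. Every intact seat that has finished Step 2 used one of the sets containing $i$. Hence $w_{ji}=1$.

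By Lemma~\ref{lem:store}(b), all the values appearing in $T_j$ are already determined. Adding $\delta Z(X)Z(Y)$ to the polynomial chosen by $i$ adds $\delta$ to $r_i$. By Lemma~\ref{lem:store}(c), it leaves unchanged the adversary's view, the value $v_j$, the weights, and the other stored values. So $r_i$ is uniform given these data. Except with probability $O(m\eta+1/|\bF|)\le n^{-5}$, the point $T_j$ is therefore farther than $(m+1)\eta$ from both $0$ and $v_j$, modulo $1$. Each honest seat $j'$ has $|v_{j'}-v_j|\le\eta$, and has $T_{j'}$ within $m\eta$ of $T_j$ modulo $1$. All honest seats then enter Step 5 with the same bit, and none fails.
\end{proof}

\begin{lemma}[\cite{BKR94}]
\label{lem:select}
Suppose seats approve candidates over time, and a candidate approved by one honest seat is approved by all of them within time $O(1)$. There is a gadget $\Select_h$, with one call to $\Agree$ per candidate, such that all outputs of intact seats are one and the same set. This set has at least $h$ candidates, each already approved by an honest seat. Once $h$ candidates have been approved by honest seats, within time $O(\log n)$ all honest seats output or the committee stalls.
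\end{lemma}
\begin{proof}
A seat starts a candidate's call with input $1$ upon approving it. Once $h$ calls have returned $1$, it starts all remaining calls with input $0$. When all calls have returned, it outputs the candidates with result $1$. The claims about the output follow from Lemma~\ref{lem:agree}(a).

Suppose the committee does not stall. No honest seat inputs $0$ before seeing $h$ ones, so some honest seat sees $h$ ones. Those candidates are approved by all honest seats, which therefore start those calls and also see $h$ ones. They then start and finish every call.
\end{proof}

\subsection{Drawing and Sending Gadgets}
\label{sec:draw}
The gadget $\Draw$ produces sharings of a list of values. For each value in the list, each seat hands out the rows of a uniformly random symmetric polynomial, and the committee runs $\Store$ on them. A seat approves $i$ once it has output in all of $i$'s calls to $\Store$. The committee runs $\Select_{d+1}$, and each drawn value is the sum of the selected seats' contributions. The drawn values are determined once an intact seat has its shares, and at least one selected seat is honest. Unless the committee stalls, $\Draw$ ends within time $O(\log n)$.

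The gadget $\Send$ passes a value $s$, shared in a committee $K$, to a committee $K'$. Let $F$ be the symmetric polynomial, of the degree used by $K'$, whose constant term is $s$ and whose other coefficients are values drawn by $K$. Each coefficient of the row $F(j,Y)$ is a linear combination of values shared in $K$, and $K$ opens it to seat $j$ of $K'$. Then $K'$ runs $\Store$ on these rows.

\section{Gadgets for the Grid}
\subsection{Cells and Planes}
Let $u\ge3$ be an absolute constant, chosen in Section~\ref{sec:protocol}. Put
\[
\ell=\lceil n^{1/u}\rceil,\qquad N=\ell^u\in[n,2n],\qquad M=\ell^{u-2},\qquad\theta=\log^{-4}n,\qquad\rho=16^{-u}/4.
\]
The points of $[\ell]^u$ are called \emph{cells}. We number them $1,\dots,N$, and we also write a cell as $(p,a)$ with $p\in[\ell]^2$ and $a\in[\ell]^{u-2}$. \emph{Plane $a$} is the flat $[\ell]^2\times\{a\}$.

Let $\sigma=\epsilon(\theta/2^{u+3})^u$. A power of an explicit constant-degree expander \cite{HLW06} gives an $m_0$-regular multigraph on the $n$ parties, with $m_0=\poly\log n$, whose nontrivial eigenvalues are at most $\sigma m_0$ in absolute value. Cell number $j$ is the committee whose seats are the neighbors of party $j\bmod n$. Put $d_0=\lfloor(m_0-1)/4\rfloor$. The committee $K_a$ of plane $a$ has $\ell^2m_0$ seats, namely a separate copy of each seat of each cell in that plane.

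A cell is \emph{bad} if more than $(1/4-\epsilon/2)m_0$ of its seats are corrupted. It is \emph{dead} if it lies in the $(\theta/2)$-closure of the bad cells, and \emph{live} otherwise. A plane is live if it contains a live cell. These terms refer to all corruptions in the execution, while ``live at $\tau$'' refers to those made by the moment $\tau$. The dead set only grows with time.

\begin{lemma}
\label{lem:live}
The dead set is $\theta$-closed and has at most $u\theta N$ cells. Live cells and the committees of live planes are sound.
\end{lemma}
\begin{proof}
Consider the corrupted fraction among the neighbors of a random party. Its mean is at most $1/4-\epsilon$, and its variance is at most $\sigma^2/4$ by the eigenvalue bound. By Chebyshev's inequality, at most $2\sigma^2n/\epsilon^2$ cells are bad. By Lemma~\ref{lem:closure}, the number of dead cells is at most $(2^{u+2}/\theta)^u\cdot2\sigma^2n/\epsilon^2<N$. Fact~\ref{fact:slices} now gives the size bound. It also shows that at most a $2\theta$ fraction of a live plane is dead. The corrupted fraction of that plane's committee is then at most $1/4-\epsilon/2+2\theta<1/4$.
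\end{proof}

In the next two lemmas, $W$ is any $\theta$-closed set containing the dead cells. The gadgets themselves do not depend on $W$.

\subsection{Counting Gadget}
\begin{lemma}
\label{lem:count}
There is a gadget $\Count$, costing $\tilde O(NM\ell)$ bits, in which each seat of a cell inputs a set of planes and outputs a number $c(a)$ for every plane $a$. Suppose that in each cell $x\notin W$, all honest seats that start have the same input $S_x$. Put $S_x=\emptyset$ if none starts, and let $\nu(a)=|\{x\notin W:a\in S_x\}|$.
\begin{enumerate}[label=(\alph*)]
\item Every output of an honest seat outside $W$ satisfies $|c(a)-\nu(a)|\le2u\theta N$ for all $a$.
\item If there is such an output, then at least $(1-2u\theta)N$ cells outside $W$ have an honest seat that has started.
\item If all honest seats outside $W$ start, they all output within time $u$.
\end{enumerate}
\end{lemma}
\begin{proof}
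A seat lets $c_0$ be the indicator vector of its input. For $i=1,\dots,u$, it sends $c_{i-1}$ to all seats on its direction-$i$ line. It \emph{hears} a cell once $m_0-d_0$ of that cell's seats have sent vectors. It then takes their coordinatewise median, clipped to $[0,\ell^{i-1}]$. It lets $c_i$ be the sum of these medians over the first $\lceil(1-\theta)\ell\rceil$ cells it hears. The output is $c_u$.

A line through a cell outside $W$ has more than $(1-\theta)\ell$ cells outside $W$, which gives (c). The median for such a cell lies between values sent by its honest seats.

Let $\Phi$ be the flat through $x\notin W$ with free directions $1,\dots,i$. We claim that, at an honest seat of $x$, the value $c_i(a)$ is within $2i\theta\ell^i$ of the contribution of $\Phi$ to $\nu(a)$. This is clear for $i=0$. For $i>0$, at most $2\theta\ell$ cells on the line are omitted from the sum or lie in $W$, and each causes an error of at most $\ell^{i-1}$. By induction, each other cell causes an error of at most $2(i-1)\theta\ell^{i-1}$. This proves the claim, and hence (a). The same induction shows that at least $((1-2\theta)\ell)^i$ cells of $\Phi\setminus W$ have started, which gives (b).
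\end{proof}

\subsection{Code Switching Gadget}
We use a randomized form of direction-by-direction encoding, in which every line has its own random coefficients.

\begin{definition}
\label{def:enc}
An \emph{encoding} of $s\in\bF$ assigns a value $s_p$ to each string $p$ over $[\ell]$ of length at most $u$, with $s_\emptyset=s$. For each $p$ of length less than $u$, there must be a polynomial $g_p$ of degree at most $\ell/2$ such that
\[
g_p(0)=s_p\qquad\text{and}\qquad g_p(\xi)=s_{p\xi}\quad\text{for all }\xi\in[\ell].
\]
\end{definition}

An encoding is a linear function of $s$ and the nonconstant coefficients of the $g_p$. Cell $x$ will store $s_x$. The next lemma is an asynchronous counterpart of the decoder in \cite[Section~3.2]{ABGNV26}.

\begin{lemma}
\label{lem:unenc}
There is a gadget $\Unenc$, costing $\tilde O(N\ell)$ bits, in which each seat of a cell may be handed one field element. Suppose all honest seats outside $W$ start it. Let $Y$ be a set of more than $(1-4\rho)N$ cells outside $W$, all of whose honest seats are handed a value.
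\begin{enumerate}[label=(\alph*)]
\item All honest seats outside $W$ output within time $u$.
\item If the values handed out in each $x\in Y$ equal $s_x$ for one encoding of $s$, then all these outputs equal $s$.
\end{enumerate}
\end{lemma}
\begin{proof}
Call the value handed to a seat $v_u$. For $i=u,\dots,1$, a seat that has $v_i$ sends it to all seats on its direction-$i$ line. A seat hears a cell once $m_0-d_0$ of that cell's seats have sent values, and it takes the most frequent one. After hearing $\lceil7\ell/8\rceil$ cells, it looks for a polynomial of degree at most $\ell/2$ that disagrees with fewer than $\ell/8$ of their values. There is at most one, since two would agree on more than $5\ell/8$ points. The seat sets $v_{i-1}$ to its constant term, or to $0$ if there is none. It does this whether or not it has obtained $v_i$ itself. The output is $v_0$.

Let $X_u$ be the complement of $Y$. Let $X_{i-1}$ be the union of the direction-$i$ lines having at least $\ell/16$ cells in $X_i$. We claim that each honest seat of a cell $x\notin W\cup X_i$ obtains $v_i$, and that $v_i=s_{x_1\cdots x_i}$ in case (b). This holds for $i=u$. If $x\notin W\cup X_{i-1}$, then fewer than $\theta\ell+\ell/16\le\ell/8$ cells on its direction-$i$ line lie in $W\cup X_i$. By induction every other cell on the line is eventually heard. In case (b), each supplies the correct evaluation of $g_{x_1\cdots x_{i-1}}$. This proves the claim for $i-1$.

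Also by induction, if $x\in X_i$, then the flat through $x$ with free directions $i+1,\dots,u$ has at least $(\ell/16)^{u-i}$ cells in $X_u$. Since $|X_u|<4\rho N=(\ell/16)^u$, the set $X_0$ is empty.
\end{proof}

\section{Common Coin}
\begin{theorem}
\label{thm:coin}
There is a $1/4$-coin against $(1/4-\epsilon)n$ adaptive corruptions that sends $O(n^2)$ bits in every execution and takes expected time $O(\log n)$.
\end{theorem}

\subsection{Construction}
\label{sec:protocol}
Fix a balanced map $\beta:\bF\to\{0,1\}$, and let $f$ be the function in Lemma~\ref{lem:resilient}, with one input for each plane. A party starts the coin by starting Steps 1--3 concurrently in all its seats. A committee makes one call to $\Draw$ for all the values it needs, including those used by $\Send$. A seat begins the openings in $\Send$ only once it holds all its shares for that step.
\begin{enumerate}
\item \textbf{Encode within a plane.} Each $K_a$ draws a secret $s^a$, and the coefficients of an encoding of $s^a$ for the strings of length less than $2$. For each $p\in[\ell]^2$, it uses $\Send$ to pass $s^a_p$ to cell $(p,a)$.
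\item \textbf{Encode across planes.} Each cell $(p,a)$ draws the coefficients for the strings beginning with $p$, and uses them to continue the encoding from its stored value. For each $y\in[\ell]^{u-2}$, it uses $\Send$ to pass $s^a_{py}$ to cell $(p,y)$. We call the value stored there that cell's \emph{symbol for $a$}.
\item \textbf{Select.} A seat approves plane $a$ once it has a share of its cell's symbol for $a$. Each cell $x$ runs $\Select_h$ with $h=\lceil(1-u\theta)M\rceil$, obtaining $S_x$.
\item \textbf{Count.} The cells run $\Count$ on the sets $S_x$. A seat \emph{expects} plane $a$ if $c(a)\ge(1-2\rho)N$.
\item \textbf{Reveal.} After finishing Step 4, a seat of cell $x$ takes part in opening the symbols for all $a\in S_x$ to the seats of $x$. It also starts one call to $\Unenc$ for every plane, and hands each opened symbol to the corresponding call.
\item \textbf{Combine.} A seat waits for the outputs of the planes it expects, and applies $\beta$ to them. It evaluates $f$ on these bits, using $0$ for all other planes.
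\item \textbf{Spread.} For $j\in[n]$, the seats of cell number $j$ send their results to party $j$. That party sends everyone the majority of the first $m_0-d_0$ results. Each party outputs the majority of the first $\lceil3n/4\rceil$ such bits, taking one from each sender.
\end{enumerate}

An \emph{alarm} ensures termination in the unlikely event that committees stall. A seat of a cell that fails in $\Agree$ reports this to its cell. A seat of $K_a$ that fails reports this to all cells of plane $a$. A seat of a cell raises the alarm if either:
\begin{itemize}
\item it has reports from $d+1$ seats of one committee, for that committee's value of $d$; or
\item on some line through its cell, at least $\theta\ell/2$ cells each have $d_0+1$ seats that have announced the alarm.
\end{itemize}
It announces the alarm on all lines through its cell and, in cell number $j\le n$, to party $j$. It otherwise continues as before. If party $j$ receives $d_0+1$ such announcements before sending its bit in Step 7, it sends $0$ as that bit.

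\paragraph{Cost.} Step 1 costs $\tilde O(M\ell^{c_0})$ bits for an absolute constant $c_0$ that does not depend on $u$. We fix $u\ge\max\{c_0,3\}$, so this is $\tilde O(MN)$. In Steps 2 and 3, each cell makes $\tilde O(M)$ openings and calls to $\Store$ and $\Agree$, each costing $\poly\log n$. Steps 4 and 5 cost $\tilde O(NM\ell)$, which also covers the alarm. Thus everything except the all-to-all round in Step 7 costs
\begin{equation}
\label{eq:cost}
\tilde O(NM\ell)=\tilde O(n^{2-1/u})
\end{equation}
bits, including labels. That round consists of $n^2$ messages of constant length.

\subsection{Termination}
Call an execution \emph{clean} if no honest seat of a sound committee fails. There are at most $n^3$ calls to $\Agree$, so an execution is clean with probability at least $1-n^{-2}$.

\begin{lemma}
\label{lem:term}
All honest parties output in every execution. In a clean execution they do so within time $O(\log n)$, no honest seat of a live cell raises the alarm, and all such seats finish Step 6.
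\end{lemma}
\begin{proof}
Call a live cell \emph{alarmed} if all its honest seats eventually raise the alarm. Let $W$ consist of the dead cells and the alarmed cells. A line through a cell outside $W$ has fewer than $\theta\ell/2$ cells of each kind, so $W$ is $\theta$-closed. Neither a cell outside $W$ nor the committee of its plane stalls, since otherwise that cell would be alarmed.

We show that all honest seats outside $W$ finish Step 6. Each cell $(p,a)\notin W$ stores its value in Step 1 and performs all its openings in Step 2. Let $x=(p,y)\notin W$. By Fact~\ref{fact:slices} for the flat $\{p\}\times[\ell]^{u-2}$, at least $h$ planes $a$ have $(p,a)\notin W$. Cell $x$ stores its symbols for all of these, and so finishes Step 3. By Lemma~\ref{lem:count}(c), it finishes Step 4.

If an honest seat of $x$ expects $a$, then Lemma~\ref{lem:count}(a) gives $\nu(a)\ge(1-2\rho-2u\theta)N>(1-4\rho)N$. Each cell counted in $\nu(a)$ opens its symbol for $a$, by Lemma~\ref{lem:store}. Lemma~\ref{lem:unenc}(a) therefore gives the seat an output for $a$.

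Hence every honest party $j$ whose cell is live sends a bit in Step 7, whether or not that cell is alarmed. There are at least $(3/4+\epsilon)n-u\theta N\ge3n/4$ such parties, so all honest parties output.

In a clean execution, the first honest seat of a live cell to raise the alarm would need announcements from $\theta\ell/2$ dead cells on one of its lines. There are fewer dead cells than that. So no such seat raises the alarm, $W$ is the dead set, and each step above takes time $O(\log n)$.
\end{proof}

\subsection{Secrecy}
Let $\tau$ be the first moment at which Step 4 is finished by a seat that is then intact and whose cell is then live. We cut the execution just before this seat begins Step 5. Such a moment exists in every clean execution.

Let $\nu_\tau(a)$ count the cells $x$ that are live at $\tau$ and in which a seat intact at $\tau$ has started $\Count$ with $a\in S_x$. Define the \emph{core}
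\[
G=\{a:\text{plane $a$ is live at $\tau$ and }\nu_\tau(a)\ge(1-\rho)N\}.
\]

\begin{lemma}
\label{lem:core}
The core omits at most $M/\log^3M$ planes. For each $a\in G$, an intact seat of $K_a$ has finished $\Draw$ by $\tau$, so $s^a$ is determined.
\end{lemma}
\begin{proof}
Applying Lemma~\ref{lem:count}(b) at $\tau$ gives $\sum_a\nu_\tau(a)\ge(1-2u\theta)Nh\ge(1-3u\theta)NM$. So at most $3u\theta M/\rho$ planes have $\nu_\tau(a)<(1-\rho)N$. By Lemma~\ref{lem:live}, at most $u\theta M$ planes are not live at $\tau$. The sum of these bounds is $O(M/\log^4n)$.

For $a\in G$, at most a $2\theta$ fraction of plane $a$ is dead at $\tau$. So some cell $(p,y)$ counted in $\nu_\tau(a)$ has $(p,a)$ live at $\tau$. By Lemma~\ref{lem:store}(b), an intact seat of $(p,y)$ has decoded a row sent by $(p,a)$. An intact seat of $(p,a)$ has therefore sent shares, and had earlier output in the $\Store$ of Step 1. By the same reasoning an intact seat of $K_a$ has sent shares, and so has finished $\Draw$.
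\end{proof}

Call a seat \emph{hidden} if, at $\tau$, it is intact and belongs to a live cell or to the committee of a live plane. The \emph{record} is the entire execution up to $\tau$ with one omission: outside $\Agree$, we delete the field elements that hidden seats choose, compute, or send to one another. The record determines the adversary's view, the hidden seats, and $G$.

\begin{lemma}
\label{lem:secret}
Conditioned on the record, the secrets $(s^a)_{a\in G}$ are independent and uniform.
\end{lemma}
\begin{proof}
In this proof, ``live,'' ``dead,'' and ``intact'' refer to the moment $\tau$. Fix all randomness except the list $\omega$ of polynomials chosen in $\Draw$, which is uniform in a finite vector space. Fix a record, a plane $a\in G$, and $\delta\in\bF$. We construct a translation of $\omega$, depending only on these, that preserves the record, adds $\delta$ to $s^a$, and leaves the other secrets unchanged. The conditional distribution of $(s^a)_{a\in G}$ is then invariant under all translations, which proves the lemma.

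We first construct an encoding of $\delta$ that vanishes wherever data can leak. A string $p$ of length at most $2$ is \emph{blocked} if all cells of plane $a$ beginning with $p$ are dead. A longer string is blocked if all cells beginning with it are dead. The empty string is not blocked. By Fact~\ref{fact:slices}, an unblocked $p$ has fewer than $\theta\ell$ blocked extensions $p\xi$. (For $|p|=2$, note that the flat $\{p\}\times[\ell]^{u-2}$ contains the live cell $(p,a)$.)

For unblocked $p$, choose $z_p$ of degree at most $\ell/2$ with $z_p(0)=1$ that vanishes at those $\xi$. For blocked $p$, let $z_p=1$. Then
\[
\delta_\emptyset=\delta,\qquad\delta_{p\xi}=\delta_p\,z_p(\xi)
\]
defines an encoding of $\delta$. It is zero on every blocked string and on every extension of one.

For each committee $K$ of a live cell or plane, choose $Z_K$ as in Lemma~\ref{lem:store}(c). We prescribe the following changes to the values drawn by $K_a$ and by the live cells of plane $a$.
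\begin{itemize}
\item Each encoding polynomial $g_p$ changes by $\delta_pz_p$.
\item The symmetric polynomial used to send $s^a_p$ to a live cell $K'$ changes by $\delta_pZ_{K'}(X)Z_{K'}(Y)$. If $K'$ is dead, then $\delta_p=0$ and that polynomial does not change.
\end{itemize}
The constant terms of these changes are consistent with one another, so only $s^a$ and drawn coefficients need to be altered.

To add $\lambda$ to a value drawn by $K$, take the first intact seat selected in its $\Draw$, and add $\lambda Z_K(X)Z_K(Y)$ to that seat's polynomial for this value. A live cell in which no intact seat has finished $\Draw$ has sent no shares from its intact seats, and we leave its randomness alone. This defines the translation.

We check by induction over the events up to $\tau$ that the record is preserved. As long as it is, the adversary acts as before. By Lemma~\ref{lem:store}(c) and linearity, when a value shared in $K$ changes by $\lambda$, the share of each intact seat $i$ changes by $\lambda Z_K(i)$. This amount is zero at corrupted seats. Hence an opening of that value ends at the same point, and its result changes by $\lambda$.

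In $\Send$, the row opened to seat $j$ of a live cell $K'$ thus changes by $\delta_pZ_{K'}(j)Z_{K'}(Y)$, as Lemma~\ref{lem:store}(c) requires. If the recipient is corrupted or belongs to a dead cell, then every value opened to it has $\lambda=0$, so even the individual shares it receives are unchanged. A seat that is not hidden therefore has the same randomness and receives the same messages as before. Finally, no hidden seat has begun Step 5, by the definition of $\tau$ and because the dead set only grows. So the record is unchanged.
\end{proof}

\subsection{Delivery}
We now show that corruptions made after $\tau$ cannot affect the secrets of the core.

\begin{lemma}
\label{lem:deliver}
In a clean execution, every honest seat of a live cell expects every $a\in G$, and obtains the output $s^a$ for it.
\end{lemma}
\begin{proof}
Fix $a\in G$, and let $W$ be the final dead set. Let $Y$ consist of the cells $(p,y)\notin W$ that are counted in $\nu_\tau(a)$ and for which $(p,a)$ is live at $\tau$. Then
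\[
|Y|\ge(1-\rho-u\theta-2\theta)N.
\]
By Lemma~\ref{lem:select}, all honest seats of each $x\in Y$ start $\Count$ with $a\in S_x$. By Lemma~\ref{lem:count}(a), every honest seat outside $W$ has $c(a)\ge|Y|-2u\theta N\ge(1-2\rho)N$, and so expects $a$.

Form an encoding of $s^a$ from the coefficients drawn by $\tau$ in $K_a$ and in the cells of plane $a$ that are live at $\tau$. Set all other coefficients to zero. Let $x=(p,y)\in Y$. Both $K_a$ and cell $(p,a)$ are sound at $\tau$. Hence all rows for plane $a$ that intact seats of $x$ have decoded in Step 2 by $\tau$ belong to one symmetric polynomial, whose constant term is $s^a_x$. An intact seat of $x$ has output in this call to $\Store$ by $\tau$, and $x$ stays sound. By Lemma~\ref{lem:store}(b), its symbol for $a$ is $s^a_x$, even if all of plane $a$ is corrupted later. The claim now follows from Lemma~\ref{lem:unenc}(b).
\end{proof}

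\begin{proof}[Proof of Theorem~\ref{thm:coin}]
The cost was bounded in Section~\ref{sec:protocol}, and termination is Lemma~\ref{lem:term}. Until all honest parties output, some message between honest parties is in transit. Otherwise the adversary could fall silent and prevent termination. The time is thus always $O(n^2)$, and it is $O(\log n)$ with probability $1-n^{-2}$. This gives the expected time.

Fix $b\in\{0,1\}$. By Lemmas~\ref{lem:core}, \ref{lem:secret}, and~\ref{lem:resilient}, given any record, the bits $(\beta(s^a))_{a\in G}$ force $f=b$ with probability at least $0.3$. So with probability at least $0.3-n^{-2}\ge1/4$, the execution is clean and these bits force $f=b$. By Lemma~\ref{lem:deliver}, all honest seats of live cells then compute $b$, whatever values they hold for planes outside $G$. At most $n/4$ parties send a bit other than $b$ in Step 7, so all honest parties output $b$.
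\end{proof}

\section{Byzantine Agreement}
\subsection{Agreement Among All Honest Parties}
\begin{theorem}[Main result on agreement]
\label{thm:ba}
For every fixed $0<\epsilon<1/4$ and all large $n$, there is an asynchronous protocol with the following properties against $(1/4-\epsilon)n$ adaptive corruptions. In every execution, all honest outputs are the same bit, and this bit is the input of an honest party. With probability $1$ all honest parties output. In expectation, the protocol uses $O(n^2)$ bits, $O(\log n)$ time, and $\poly(n)$ local computation.
\end{theorem}
\begin{proof}
View the $n$ parties as one sound committee. Each party keeps an estimate, which is initially its input, and repeats the following phase.
\begin{enumerate}
\item Run $\Narrow_3$ on the estimate, obtaining $v$. If $v\in\{0,1\}$ and no output has been made, output $v$.
\item Run a fresh copy of the coin in Theorem~\ref{thm:coin}, obtaining $b$. Set the estimate to $\mathbf 1[v>(1+b)/3]$.
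\end{enumerate}
A party that outputs in phase $r$ starts nothing after Step 1 of phase $r+1$.

If the honest estimates agree at the start of a phase, then all honest parties obtain that bit as $v$. In particular, a unanimous input is output in the first phase. Let $r$ be the first phase in which an honest party outputs, and let $e$ be its output. All honest parties complete phase $r$. Their values are within $1/8$ of $e$, so they all adopt the estimate $e$, whatever the coin returns. Hence they all output $e$ by phase $r+1$.

Now consider the moment at which an intact party first starts the coin of some phase, and let $v^*$ be its value. By Lemma~\ref{lem:narrow}, all honest values in this phase lie in $[v^*-1/8,v^*+1/8]$. This interval misses $(1+b)/3$ for some $b\in\{0,1\}$, and none of the coin's randomness has been used yet. Conditioned on the past, with probability at least $1/4$ all honest parties obtain that $b$ and adopt the same estimate, unless one of them output in an earlier phase. So phase $r$ is started with probability $O((3/4)^r)$. Including its label, that phase costs $O(n^2\log(r+1))$ bits and expected time $O(\log n)$. Summing over $r$ gives the bounds.
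\end{proof}

The parties can also halt explicitly, at a cost of $O(n^2)$ further bits, by the standard rule of \cite{Bra87a}. With $d=\lfloor(n-1)/4\rfloor$, each party announces its output, repeats a bit announced by $d+1$ parties, and halts with a bit announced by $2d+1$ parties.

\subsection{Almost-Everywhere Agreement}
\begin{theorem}
\label{thm:ae}
There is an absolute constant $\gamma>0$ such that, in the setting of Theorem~\ref{thm:ba}, some protocol sends $O(n^{2-\gamma})$ bits and has the following guarantee. With probability at least $1-1/n$, all but $O(n/\log^4n)$ honest parties output the same bit, and this bit is the input of an honest party.
\end{theorem}
\begin{proof}
Let $R=\lceil10\log n\rceil$. At the outset, the parties start Steps 1--3 of $R$ independent coins. Each seat of a cell keeps an estimate, which is initially its party's input.

In phase $r\in[R]$, each cell runs $\Agree$ on its seats' estimates. The cells then run $\Count$ with a single candidate, which a cell includes if it agreed on $1$. A seat that obtains the count $c$ performs Steps 4--6 of coin $r$, obtaining $b$, and sets its estimate to $\mathbf 1[c/N>(1+b)/3]$. At the end, party $j$ outputs the majority of the first $m_0-d_0$ final estimates sent by cell number $j$. By \eqref{eq:cost}, the total cost is $\tilde O(n^{2-1/u})$.

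Except with probability $O(Rn^{-2})$, no honest seat of a sound committee fails. The proof of Lemma~\ref{lem:term}, with $W$ the dead set, then shows that all honest seats of live cells finish all phases. By Lemmas~\ref{lem:live} and~\ref{lem:count}, once their estimates agree they never change. In particular, a unanimous input is preserved.

Consider the moment $\tau$ of coin $r$. By Lemma~\ref{lem:count}(b), at least $(1-2u\theta)N$ cells that are live at $\tau$ have already agreed on their bit for phase $r$. Let $\varphi N$ be the number of cells live at $\tau$ that have agreed on $1$. At most $u\theta N$ cells die later. So every count obtained by an honest seat of a live cell is within $5u\theta N$ of $\varphi N$. Choose $b$ with $|(1+b)/3-\varphi|\ge1/6$. This choice depends only on the record. If the core forces $f=b$, then all these seats adopt the same estimate, by Lemma~\ref{lem:deliver}.

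The proof of Lemma~\ref{lem:secret} allows the randomness of the other coins to be fixed. Hence the core forces $f=b$ with probability at least $0.3$, whatever happened in earlier phases. The probability that this occurs in no phase is at most $0.7^R\le n^{-5}$. Otherwise all honest parties with a live cell output the same bit, and at most $u\theta N$ parties have a dead cell.
\end{proof}

\end{document}
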